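\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in, letterpaper]{geometry}
\usepackage{amsmath, amssymb, amsthm, cite}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\NSW}{\mathrm{NSW}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{A simple auction algorithm \\ for Nash Social Welfare with submodular valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Li and Vondr\'ak \cite{LV21} that Nash Social Welfare with submodular valuations can be approximated within a constant factor. The algorithm is a single ascending auction, and its factor is $2+\epsilon$.
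\end{abstract}

\section{Introduction}

This paper concerns the following allocation problem.

\paragraph{Nash Social Welfare (NSW).}
There is a set $\cG$ of $m$ indivisible items and a set $\cA$ of $n$ agents, and agent $i$ has a valuation $v_i:2^{\cG}\to\RR_+$. The task is to split $\cG$ into bundles $S_1,\ldots,S_n$ so that
$$ \NSW(S_1,\ldots,S_n)=\Big(\prod_{i\in\cA} v_i(S_i)\Big)^{1/n} $$
is as large as possible. We write $\OPT$ for the maximum.

\medskip

The objective originates in bargaining theory \cite{Nash50}. Maximizing it is APX-hard already for additive valuations \cite{Lee17}. In that case, constant factors have been obtained from market equilibria \cite{CG18}, from stable polynomials \cite{AGSS17}, and from integral allocations with nearly balanced prices \cite{BKV18}.

For submodular valuations, Garg, Kulkarni and Kulkarni \cite{GKK20} gave an $O(n\log n)$-approximation and showed that beating $\frac{e}{e-1}$ is NP-hard. Li and Vondr\'ak \cite{LV21} proved the first constant factor, $380$, by extending the work of Garg, Husi\'c and V\'egh on Rado valuations \cite{GHV21}. The simplest earlier proof that we know is the $(4+\epsilon)$-approximation of Garg, Husi\'c, Li, V\'egh and Vondr\'ak \cite{GHLVV23}, which uses local search. Chekuri, Kulkarni, Mehta and Vondr\'ak \cite{CKMV25} reach the factor $5$ by canceling cycles in a fractional allocation. These three proofs follow a common plan: set aside the items of an optimal matching, allocate the other items, and then match the reserved items again. Each therefore needs an analysis of the middle phase, an exchange argument for the two matchings, and a calculation that joins them. A different route, which rounds a configuration LP and also handles weighted agents, gives the best previous factor known to us, $3.56+\epsilon$ \cite{FHLZ25,BFHLZ25}.

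\paragraph{Our result and techniques.}

\begin{theorem}[Main Result]
\label{thm:main}
For every $\epsilon>0$, Nash Social Welfare with monotone submodular valuations has a deterministic $(2+\epsilon)$-approximation algorithm that uses only value queries and runs in time polynomial in the input size and $1/\epsilon$.
\end{theorem}

Our algorithm is one loop. Items have prices that rise, and agents have target values that fall. An agent below her target buys an item if one is worth its price, and otherwise lowers her target. We show that at every moment,
$$ \OPT\le(2+\epsilon)\Big(\prod_{i\in\cA}\max\{\text{target of $i$},\ \text{value held by $i$}\}\Big)^{1/n}. $$
When all targets are met, this is the approximation guarantee. Before then, it keeps the unmet targets from getting too small, which bounds the running time. The proof of Theorem~\ref{thm:main} involves no matching, relaxation, rounding or modified valuations, and its only outside ingredient is the AM--GM inequality.

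Several of the ideas have earlier sources. Auctions in which agents outbid each other for items are classical \cite{KC82}. Multiplicative price increments were used to compute market equilibria in \cite{GK06}, and in \cite{GHV19} to compute fractional equilibria that can be rounded for NSW in special classes of valuations. Geometrically decreasing targets appear in work on maximin shares \cite{BK17}. Of the three invariants in Lemma~\ref{lem:inv}, the first is the supporting-price property used for utilitarian welfare in \cite{DNS10}. The second is a form of the ``up to one item'' condition on spending from \cite{BKV18}. The third is close to conditional equilibrium \cite{FKL12} and to the marginal-price bound for local optima in \cite{GHLVV23}. Charging expensive items multiplicatively, as we do in Lemma~\ref{lem:opt}, goes back to Cole and Gkatzelis \cite{CG18}. Our contribution is an auction that maintains all three invariants for submodular agents, and the observation that nothing more is needed.

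\section{Preliminaries}

\paragraph{Notation.}
We abbreviate $S\cup\{j\}$ to $S+j$, $S\setminus\{j\}$ to $S-j$, and $v(\{j\})$ to $v(j)$. Marginal values are written $v(j\mid S)=v(S+j)-v(S)$. For a vector $p$ indexed by items, $p(T)=\sum_{j\in T}p_j$.

\paragraph{Monotone Submodular Functions.}
A function $v:2^\cG\to\RR_+$ is monotone if its marginal values are nonnegative. It is submodular if $v(j\mid S)\le v(j\mid T)$ whenever $T\subseteq S$ and $j\notin S$. For a function with both properties, adding the items of $T\setminus S$ to $S$ one at a time gives
\begin{equation}
\label{eq:sub}
v(T)\le v(S\cup T)\le v(S)+\sum_{j\in T\setminus S}v(j\mid S)\qquad\text{for all } S,T\subseteq\cG.
\end{equation}
We do not require $v(\emptyset)=0$.

\paragraph{Value Queries.}
A value query returns the rational number $v_i(S)$ for a given $i$ and $S$. The input size consists of $n$, $m$ and the maximum bit length of a value. The query bounds of \cite{LV21,GHLVV23} do not depend on the bit length. Appendix~\ref{sec:start} shows that the same is true of our auction if it is started from a different state.

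\section{Our algorithm and analysis}

\begin{algorithm}[htbp]
\caption{\bf Auction for Nash Social Welfare}
\label{alg:auction}
\begin{algorithmic}[1]
\Procedure{Auction}{$\cA,\cG,v_1,\ldots,v_n,\delta$}
  \State $S_i:=\emptyset$ and $t_i:=v_i(\cG)$ for all $i\in\cA$; \ $p_j:=\delta/m$ for all $j\in\cG$ \label{line:init}
  \While{some agent $i$ has $v_i(S_i)<t_i$}
    \If{some item $j\notin S_i$ has $v_i(j\mid S_i)\ge(1+\delta)\,t_i\,p_j$}
      \State $p_j:=(1+\delta)\,p_j$; \ add $j$ to $S_i$, taking it from its holder if it has one
    \Else
      \State $t_i:=t_i/(1+\delta)$
    \EndIf
  \EndWhile
  \State Hand out the unsold items arbitrarily and return $(S_1,\ldots,S_n)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{alg:auction} has a step size $\delta\in(0,1]$, and all choices of agents and items in it are arbitrary. Put
$$ \gamma=1+\delta,\qquad \alpha=\gamma^2(2+\delta). $$
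We call $p_j$ the \emph{price} of item $j$ and $t_i$ the \emph{target} of agent $i$. The agent is \emph{unsatisfied} if $v_i(S_i)<t_i$.

Think of agent $i$ as trying to obtain value $t_i$ for one unit of money, so that she will pay up to $v_i(j\mid S_i)/t_i$ for item $j$. She buys only while unsatisfied, so only her latest purchase can take her over budget. It may do so by any amount. However, if her bundle costs $r>1$, then it is worth at least $r$ times her target, while the overspending raises our upper bound on $\OPT^n$ by a factor of at most $r$. These two effects cancel, and this is why large items need no separate treatment.

Until Section~\ref{sec:end} we assume $\OPT>0$. In particular, all targets are positive. A \emph{state} is the collection of bundles, targets and prices at a moment when the loop condition is tested.

\subsection{Invariants of the auction}

\begin{lemma}
\label{lem:inv}
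In every state, each agent $i$ satisfies the following.
\begin{enumerate}
\item[(a)] $t_i\,p(T)\le v_i(T)$ for all $T\subseteq S_i$.
\item[(b)] If $p(S_i)>1$, then $p(S_i-h_i)\le 1$ for some item $h_i\in S_i$.
\item[(c)] $v_i(T)\le\gamma^2\,t_i\,(1+p(T))$ for all $T\subseteq\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
All three hold at the start. A step by another agent can only remove an item from $S_i$ and raise a price outside the resulting bundle, and this preserves all three. It remains to consider the steps of agent $i$ herself.

Suppose that she buys $j$. Let $S$ be her old bundle and $p$ the new prices, so that $t_ip_j\le v_i(j\mid S)$. For $T\subseteq S$, property (a) in the old state and submodularity give
$$ t_i\,p(T+j)\le v_i(T)+v_i(j\mid S)\le v_i(T+j), $$
so (a) is preserved. She was unsatisfied, so $p(S)\le v_i(S)/t_i<1$, and (b) holds with $h_i=j$. Raising a price preserves (c).

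Suppose that she lowers her target from $t$ to $t/\gamma$. This preserves (a) and (b). She was unsatisfied and found nothing to buy, so \eqref{eq:sub} gives, for every $T\subseteq\cG$,
$$ v_i(T)\le v_i(S_i)+\sum_{j\in T\setminus S_i}v_i(j\mid S_i)\le t+\gamma\,t\,p(T)\le\gamma^2\cdot\frac{t}{\gamma}\cdot(1+p(T)). $$
This is (c) for the new target.
\end{proof}

\subsection{An upper bound on the optimum}

\begin{lemma}
\label{lem:opt}
In every state,
$$ \OPT^n\le\alpha^n\prod_{i\in\cA}\max\{t_i,\,v_i(S_i)\}. $$
\end{lemma}

\begin{proof}
We split the prices as $p=q+x$, where $x$ records the overspending. For each agent with $p(S_i)>1$, let $x_{h_i}=p(S_i)-1$, and let $x_j=0$ for all other items. Then $q=p-x$ is nonnegative by (b), and $q(S_i)\le1$ for every $i$. An item outside all the bundles has never been sold, so it still costs $\delta/m$. Hence $q(\cG)\le n+\delta$.

Since $q$ and $x$ are nonnegative, every $T\subseteq\cG$ satisfies
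$$ 1+p(T)\le(1+q(T))\prod_{j\in T}(1+x_j). $$
Apply (c) and this inequality to each bundle of an optimal partition $(S_1^*,\ldots,S_n^*)$, and multiply:
$$ \OPT^n\le\gamma^{2n}\cdot\prod_{i\in\cA}t_i\cdot\prod_{i\in\cA}(1+q(S_i^*))\cdot\prod_{j\in\cG}(1+x_j). $$
By AM--GM, the second product is at most $(1+q(\cG)/n)^n\le(2+\delta)^n$. By the definition of $x$, the third equals $\prod_{i}\max\{1,p(S_i)\}$. Finally, $t_i\max\{1,p(S_i)\}\le\max\{t_i,v_i(S_i)\}$ by (a).
\end{proof}

\subsection{The number of iterations}

Let $U$ be the largest value and $\mu$ the smallest positive value taken by any of the valuations, and put $K=(\alpha U/\mu)^n$.

\begin{lemma}
\label{lem:time}
The auction stops after at most $N=(n+m)\big(1+\log_\gamma(mK/\delta)\big)$ iterations.
\end{lemma}

\begin{proof}
Suppose that agent $i$ is unsatisfied. Her factor in Lemma~\ref{lem:opt} is then $t_i$, and every other factor is at most $U$. Thus $\mu^n\le\OPT^n\le\alpha^n\,t_i\,U^{n-1}$, which means that
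$$ t_i\ge U/K\quad\text{whenever agent $i$ takes a step.} $$
Each target starts at $U$ or below, so it is lowered at most $1+\log_\gamma K$ times. When agent $i$ buys an item, its new price is at most $U/t_i\le K$. Prices start at $\delta/m$, so each item is sold at most $\log_\gamma(mK/\delta)$ times.
\end{proof}

\subsection{Conclusion of the analysis}
\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta=1/\lceil10/\epsilon\rceil$, so that $\alpha\le2+10\delta\le2+\epsilon$. If $\OPT>0$, the auction stops within $N$ iterations. At that point $v_i(S_i)\ge t_i$ for all $i$, and Lemma~\ref{lem:opt} reads
$$ \OPT\le\alpha\cdot\NSW(S_1,\ldots,S_n). $$
Handing out the unsold items does not decrease any value.

The bound $N$ is polynomial in $n$, $m$, $\log(U/\mu)$ and $1/\epsilon$. An iteration takes $O(n+m)$ queries and arithmetic operations. Every price or target is its initial value times $\gamma^k$ for an integer $k$ with $|k|\le N$, so all numbers have polynomial length.

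If $\OPT=0$, then any allocation is optimal and we only have to stop in time. We stop at once if some $v_i(\cG)$ is zero. Otherwise we cut the auction off after $N$ iterations. This number can be computed in advance: $U=\max_i v_i(\cG)$, and $\mu$ is attained on a set of size at most one. Indeed, by \eqref{eq:sub} with $S=\emptyset$, every set of positive value has a subset of size at most one with positive value.
\end{proof}

\section{Conclusion}

One ascending auction suffices for a constant-factor approximation of Nash Social Welfare with submodular valuations. Its loss of $2$ has the same source as the loss of the greedy algorithm for utilitarian welfare: inequality \eqref{eq:sub} charges an optimal bundle once for what the agent already holds and once for the marginal values. It would be interesting to know whether a better bidding rule can approach the hardness threshold $\frac{e}{e-1}$ of \cite{GKK20}. Like \cite{LV21}, we have considered only agents of equal weight.

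\appendix

\section{A query bound independent of the values}
\label{sec:start}

This appendix is not needed for Theorem~\ref{thm:main}. It removes the dependence on $\log(U/\mu)$ by computing the initial state from a matching.

\begin{proposition}
The factor $2+\epsilon$ can be achieved with a number of value queries and arithmetic operations polynomial in $n$, $m$ and $1/\epsilon$ alone.
\end{proposition}

\begin{proof}
Add $n$ dummy items whose marginal values are always zero, and count them in $\cG$ and $m$. Now $m>n$. If $\OPT>0$, the agents can be matched to distinct items with $v_i(j)>0$: those with $v_i(\emptyset)>0$ take dummies, and the others take an item from their optimal bundles. So if there is no such matching, we return any allocation.

Otherwise, apply the Hungarian method \cite{Kuhn55} to the pairs with $v_i(j)>0$, with weights $\log v_i(j)$. It finds a maximum-weight matching $\tau:\cA\to\cG$ covering all agents, together with an optimal dual solution. After exponentiation, the latter consists of numbers $a_i>0$ and $b_j\ge1$ such that
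$$ v_i(j)\le a_ib_j\ \text{ for all } i,j,\qquad v_i(\tau(i))=a_ib_{\tau(i)},\qquad b_j=1\ \text{ for } j\notin\tau(\cA). $$
The method makes polynomially many additions, subtractions and comparisons of weights. We carry them out as multiplications, divisions and comparisons of values. Replace line~\ref{line:init} of the algorithm by the initial state
$$ S_i=\{\tau(i)\},\qquad t_i^0=\frac{m}{\delta}\,a_i,\qquad p_j^0=\frac{\delta}{m}\,b_j. $$

For nonempty $T$, inequality \eqref{eq:sub} gives $v_i(T)\le\sum_{j\in T}v_i(j)\le a_i\,b(T)$. Also $v_i(\emptyset)\le a_i$, by comparison with an unmatched item. Hence every $T\subseteq\cG$ satisfies
\begin{equation}
\label{eq:start}
v_i(T)\le t_i^0\,(1+p^0(T))\qquad\text{and}\qquad v_i(T)\le t_i^0\prod_{j\in T}b_j.
\end{equation}
The first inequality gives (c) in the initial state. Properties (a) and (b) are immediate, and the unmatched items cost $\delta/m$. The proofs of Lemmas~\ref{lem:inv} and~\ref{lem:opt} use nothing else about the initial state, so both lemmas still hold, and so does the approximation factor.

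It remains to count iterations. Put $K'=(\alpha m/\delta)^n$, and suppose that agent $i$ is unsatisfied. By \eqref{eq:start}, the factor of any other agent $k$ in Lemma~\ref{lem:opt} is at most $t_k^0\prod_{j\in S_k}b_j$. Therefore
$$ \OPT^n\le\alpha^n\,\frac{t_i}{t_i^0}\prod_{k\in\cA}t_k^0\prod_{j\in\cG}b_j
=K'\,\frac{t_i}{t_i^0}\prod_{k\in\cA}v_k(\tau(k))\le K'\,\frac{t_i}{t_i^0}\,\OPT^n. $$
So $t_i\ge t_i^0/K'$ whenever agent $i$ takes a step. If she buys $j$, its new price is at most $v_i(j)/t_i\le a_ib_jK'/t_i^0=K'p_j^0$. Thus each target and each price changes at most $1+\log_\gamma K'$ times, and there are $O\big(\frac{nm}{\delta}\log\frac m\delta\big)$ iterations in total.
\end{proof}

\end{document}
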